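\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\bits}{\{0,1\}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\reg}[1]{\mathsf{#1}}
\newcommand{\Qe}{\mathsf{Q}^{\parallel *}}
\newcommand{\Rent}{\mathsf{R}^{\parallel *}}
\newcommand{\PSM}{\mathsf{PSM}^{*}}
\newcommand{\PSQM}{\mathsf{PSQM}^{*}}
\newcommand{\SWAP}{\mathsf{SWAP}}
\newcommand{\wet}{\mathsf{wet}}
\newcommand{\Pad}{\mathsf{Pad}}
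\newcommand{\Tap}{\mathsf{Tap}}

\title{Running the hose both ways:\\
Classical messages suffice for entangled\\
simultaneous computation of Boolean functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider simultaneous message protocols in which Alice and Bob share
entanglement with each other, but not with the referee. Gavinsky (STOC'16) asked
whether quantum messages are more powerful than classical ones in this model.
The best general simulation of quantum messages by classical ones had
exponential cost, and Girish, May, Parham and Yuen (2025) obtained polynomial
cost for referees of constant $T$-depth.

We answer the question for all Boolean functions, partial or total:
\emph{quantum messages save at most a constant factor}. Our results are as
follows. (1) If each player sends $c$ qubits and the referee makes an arbitrary
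two-outcome measurement, then its outcome can be sampled up to error $\delta$
from $8c+O(\log(1/\delta))$ classical bits per player. (2) These bits reveal
nothing besides the outcome, so privacy also costs only a constant factor.
(3) Every bipartite unitary on $2c$ qubits can be implemented up to error
$\delta$ with one simultaneous exchange of $O(c+\log(1/\delta))$ qubits, and the
shared entanglement is returned at the end.

The proof treats one player as memoryless and reversible, as in the garden-hose
model, and interferes the two possible choices of that player. It uses
exponentially many EPR pairs. The simulation extends to relations with few valid
answers per input. For general relations the question remains open.
\end{abstract}

\section{Introduction}

In the paper that founded communication complexity, Yao~\cite{Yao79} also
proposed the \emph{simultaneous message passing} (SMP) model. Alice holds
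$x\in\bits^n$, Bob holds $y\in\bits^n$, and each sends one message to a referee.
The referee sees neither input and must announce $F(x,y)$ with probability at
least $2/3$. The cost of a protocol is the combined length of the two messages.

Quantum mechanics offers the players two resources: they can send qubits, and
they can share entanglement. In one-way and two-way communication the second
resource subsumes the first. Sender and receiver are entangled, so teleportation
replaces each qubit by two classical bits. This argument fails for simultaneous
messages, because the referee is entangled with nobody. We therefore have two
complexity measures for entangled players: $\Qe(F)$ for quantum messages and
$\Rent(F)$ for classical ones. Clearly $\Qe(F)\le\Rent(F)$. This paper is about
the other direction.

\subsection{Background}

\paragraph{Quantum simultaneous messages.}
Quantum fingerprinting~\cite{BCWW01} showed that a referee can gain a great deal
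by measuring two short quantum messages jointly. Gavinsky~\cite{Gav16} found a
partial function that is easy for $\Qe$ and exponentially harder even for
classical two-way protocols without entanglement. He left open whether $\Rent$
enjoys such an advantage too, and whether $\Qe$ can be separated from $\Rent$,
by a partial function or at least by a relation. (We follow the formulation of
these problems in~\cite[Section~1.2]{GMPY25}.)

\paragraph{Removing quantum messages.}
Messages of $c$ qubits can always be replaced by $2^{O(c)}$ classical bits: the
players repeat the protocol and perform local tomography. Girish, May, Parham
and Yuen~\cite{GMPY25} did better for simple referees. If the referee receives
$m$ qubits, uses $a$ ancillas and runs a Clifford+$T$ circuit of $T$-depth $d$,
they showed that $(O(m+a))^d$ classical bits suffice, and that the resulting
protocol is private. This solved Gavinsky's first problem. It also showed that a
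function separating $\Qe$ from $\Rent$ would yield a $T$-depth lower bound. For
an unrestricted referee, no subexponential simulation was known.

\paragraph{Non-local quantum computation.}
In a related task, Alice and Bob must apply a unitary to their quantum inputs
using entanglement and a single simultaneous exchange of messages;
see~\cite{May26} for a survey. Beigi and K\"onig~\cite{BK11} gave a protocol for
every unitary, based on port-based teleportation~\cite{IH08}. Both its
entanglement and its communication are exponential in the number of input
qubits.

The problem we address is the following.

\begin{question}[\cite{Gav16,GMPY25}]
Is there a partial Boolean function $F$ for which $\Qe(F)$ is asymptotically
smaller than $\Rent(F)$?
\end{question}

\textbf{We show that there is none.}

\subsection{Memoryless Players and Quantum Pipes}

Our construction has a parallel in the view of the garden-hose model~\cite{BFSS13} developed
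by Arunachalam and Podder~\cite{AP20}. A player without memory is one fixed map
on messages. If that map is reversible, it can be installed on all pipes at
once, with no knowledge of which pipe carries the water. Using the reversible
simulation of~\cite{LMT00}, they deduced that memoryless protocols and
garden-hose protocols are essentially the same thing.

We work with pipes made of EPR pairs. Suppose that one of many pipes is
\emph{wet}: Alice's end holds the data and Bob's end holds a blank symbol. All
other pipes are \emph{dry}, that is, maximally entangled. Let $G$ be a unitary
message map that fixes the blank, and compare two actions:
\begin{enumerate}
\item Alice applies $G$ to her end of every pipe.
\item Bob applies the transpose $G^{\mathsf T}$ to his end of every pipe.
\end{enumerate}
They have the same effect on each dry pipe. On the wet pipe, the first applies
$G$ to the data and the second does nothing.

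Now let the players share a state $\ket\psi$, and let $U$ be a unitary on it. By
teleportation, either player can collect an encrypted copy of $\ket\psi$ while
the other holds the key. We show that the collector, \emph{whichever player that
is}, can feed the encrypted state into Alice's end of a random pipe and leave
the other pipes dry. The key holder acts as the memoryless player, with the map
``decrypt, apply $U$, encrypt''. If the key holder is Alice, then $U$ gets
applied. If it is Bob, using the transposed map, then it does not.

The two runs differ in only one other respect. Two short labels, one naming the
wet pipe and one describing the key, end up in opposite hands. The exponentially
many dry pipes are in the same state in both runs. The players can therefore
perform both runs in superposition, and the referee can interfere them using
only information about the labels. This is a Hadamard test for
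$\bra\psi U\ket\psi$, and it turns out to need only classical messages.

\subsection{Our Contributions}

\paragraph{1. Classical messages simulate quantum messages.}
Our main result, Theorem~\ref{thm:main}, concerns any two-outcome measurement on
$c$ qubits of Alice and $c$ qubits of Bob. Its outcome can be sampled, up to
error $\delta$, from classical messages of
\[
8c+4\lceil\log(1/\delta)\rceil+3
\]
bits each. The players need just one copy of the state and need not know what it
is. The new referee computes an inner product modulo $2$, whatever the original
measurement was. Consequently, for every partial Boolean function $F$,
\[
\Rent(F)=\Theta\big(\Qe(F)\big).
\]
In particular, every Boolean function that has an efficient quantum SMP protocol
\emph{without} entanglement has an efficient $\Rent$ protocol. This covers the
function whose $\Rent$ complexity is asked for in~\cite[Question~4]{Gav17}.

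\paragraph{2. Privacy costs a constant factor.}
The messages in our protocol are uniformly random subject to the referee's
output. Writing $\PSM$ and $\PSQM$ for the private versions of $\Rent$ and
$\Qe$, we find that all four measures agree up to constant factors
(Corollary~\ref{cor:collapse}). This replaces the bound $(O(m+a))^d$
of~\cite{GMPY25} by $O(m)$, with no assumption on the referee.

\paragraph{3. Non-local computation with linear communication.}
Behind these results is a structural statement, Theorem~\ref{thm:swap}. Up to
local operations and shared EPR pairs, every unitary on $2c$ qubits is close to
a swap of two registers of $4c+O(\log(1/\delta))$ qubits. So every unitary has a
non-local implementation with linear communication
(Corollary~\ref{cor:nlqc}).

\paragraph{4. Relations with few answers.}
Suppose a relation has $t$-bit answers, at most $s$ of which are valid on any
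input. Then $c$-qubit messages can be replaced by $O(s^2t(c+t))$ classical bits
(Corollary~\ref{cor:relations}). We do not settle Gavinsky's question for
relations with superpolynomially many valid answers.

\subsection{Other related works}

The device of teleporting in one direction, port-teleporting back, and letting
the key holder act on every port is due to Beigi and K\"onig~\cite{BK11}. Gur,
Huang and Tang~\cite{GHT26} used it to obtain private protocols with only
classical messages for channels with classical output. Classical communication
is free in their model, and their messages contain a correction for each of
exponentially many ports. The simulation of~\cite{GMPY25} rests on Speelman's
garden-hose gadgets~\cite{Spe16}, and these techniques were extended to more
players in~\cite{GMPY26}. Buhrman et al.~\cite{BCG16} combined port-based
teleportation with memoryless protocols to obtain Bell violations.

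Lemma~\ref{lem:tap} below is a coherent form of port-based
teleportation~\cite{IH08} for one player and of port-based state
preparation~\cite{MS24} for the other. That unused ports are barely disturbed
was observed by Strelchuk, Horodecki and Oppenheim~\cite{SHO13}. Our proof of
the lemma is a convex-split argument in the style of Anshu, Devabathini and
Jain~\cite{ADJ17}. The measurement in Lemma~\ref{lem:test} is modelled on the
entanglement-assisted protocol for hidden matching; see~\cite{GKRW06}.

Interference between two branches acting on a maximally entangled state appears
in the protocol for the ABCD problem~\cite{AGL23}, and interference between two
orders of operations is the idea of the quantum switch~\cite{CDPV13}. Closest in
spirit is Bogner's recent $f$-routing protocol~\cite{Bog26}, which interferes
two Pauli operators on an exponentially large register to test a function of
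classical inputs. It has linear entanglement and exponential communication,
whereas we have the reverse. The new step in the present paper is to interfere
the two assignments of roles, so that an arbitrary unitary on unknown quantum
data leaves the same trace on the unused ports in both branches.

\subsection{Open questions and future directions}

\begin{enumerate}
\item Is there a relation that separates $\Qe$ from $\Rent$? Our protocol has two
branches, one for each choice of key holder, and so it extracts one bit from each
copy of the messages.
\item We use $O(c\,16^c/\delta^2)$ additional EPR pairs. Can this be made
polynomial when the original referee runs a circuit of polynomial size?
\item Does Theorem~\ref{thm:main} hold for three or more players?
\end{enumerate}

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and recalls the communication models.
Section~\ref{sec:model} introduces swap protocols and quantum pipes.
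Section~\ref{sec:char} constructs a short swap protocol for every unitary.
Section~\ref{sec:smp} derives the consequences for simultaneous messages.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Logarithms are to base $2$. Bit strings are added modulo $2$, and $u\cdot w$ is
their inner product modulo $2$. For two $k$-qubit registers,
$\ket\Phi=2^{-k/2}\sum_v\ket v\ket v$ is the state of $k$ EPR pairs. For
$a=(a',a'')\in\bits^{2k}$, let $P_a=\bigotimes_{i=1}^kX^{a'_i}Z^{a''_i}$.
Transposes are taken in the computational basis and $\|\cdot\|$ is the Euclidean
norm. All spaces are finite-dimensional. A linear map defined on some registers
acts as the identity on the others. Throughout, $c\ge1$ and $D=4^c$.

\paragraph{Quantum information.}
We use the following textbook facts; see~\cite{Wat18}.

\begin{fact}\label{fact:basic}
For $k$-qubit registers the following hold.
\begin{enumerate}
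\item[(a)] For every matrix $G$,
$(G\otimes I)\ket\Phi=(I\otimes G^{\mathsf T})\ket\Phi$.
\item[(b)] For every state $\rho$, $4^{-k}\sum_aP_a\rho P_a^\dagger=I/2^k$.
\item[(c)] The vectors $\ket{\Phi_a}=(P_a^\dagger\otimes I)\ket\Phi$ form an
orthonormal basis, and for every $\ket\psi$,
\[
\ket\psi_1\ket\Phi_{23}=2^{-k}\sum_a\ket{\Phi_a}_{12}\otimes P_a\ket\psi_3 .
\]
\end{enumerate}
\end{fact}

\begin{fact}[Uhlmann's theorem]\label{fact:uhlmann}
Let $\ket\alpha\in\mathcal X\otimes\mathcal Y$ and
$\ket\beta\in\mathcal X\otimes\mathcal Y'$ be unit vectors with reduced states
$\omega$ and $\tau$ on $\mathcal X$, and let
$\dim\mathcal Y\le\dim\mathcal Y'$. Then there is an isometry
$V:\mathcal Y\to\mathcal Y'$ with
$\bra\beta(I\otimes V)\ket\alpha=\Tr\sqrt{\sqrt\omega\,\tau\sqrt\omega}$.
\end{fact}

Next we recall the communication models. A partial Boolean function is a map $F$
from a subset of $\bits^n\times\bits^n$ to $\bits$. All requirements below apply
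to every input in that subset.

\begin{definition}[Entangled simultaneous messages]
Alice and Bob share a state that does not depend on their inputs. The referee
shares nothing with them. On input $(x,y)$, each player applies a local operation
depending on his or her input and sends a message of fixed length to the referee,
who outputs a bit. We write $\Qe(F)$ for the least total number of qubits sent in
a protocol that outputs $F(x,y)$ with probability at least $2/3$. We write
$\Rent(F)$ for the same quantity when the messages must be classical.
\end{definition}

\begin{definition}[Private simultaneous messages \cite{FKN94,GMPY26}]
A protocol as above is \emph{private} if it errs with probability at most $1/6$
and there are states $\pi_0,\pi_1$ such that the joint state of the messages is
within trace distance $1/6$ of $\pi_{F(x,y)}$. The least cost of a private
protocol is $\PSQM(F)$ for quantum messages and $\PSM(F)$ for classical messages.
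\end{definition}

Here trace distance is half the trace norm of the difference. Any smaller
positive constant could replace $1/6$ in our results.

\section{Swap Protocols and Quantum Pipes}\label{sec:model}

This section defines the intermediate model used in our proof and the objects
from which we build protocols in it.

\subsection{Swap Protocols}

Alice holds a $c$-qubit register $\reg A$ and Bob holds a $c$-qubit register
$\reg B$. These may be entangled with a reference register $\reg R$, on which
nobody acts.

\begin{definition}[Swap protocol]\label{def:swap}
An \emph{$\ell$-qubit swap protocol} consists of a shared pure state $\ket\Omega$
and isometries $\mathcal A_0,\mathcal A_1,\mathcal B_0,\mathcal B_1$. Both
$\mathcal A_0$ and $\mathcal A_1$ map $\reg A$ and Alice's share of $\ket\Omega$
to an $\ell$-qubit \emph{label} $\reg L_A$ and a private register $\reg W_A$ of
any size. Likewise, $\mathcal B_0$ and $\mathcal B_1$ map $\reg B$ and Bob's
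share to an $\ell$-qubit label $\reg L_B$ and a private register $\reg W_B$. For
$j\in\bits$, \emph{run $j$} on input $\ket\psi$ produces
\[
\ket{\Psi_j(\psi)}=(\mathcal A_j\otimes\mathcal B_j)\ket\psi\ket\Omega .
\]
Let $\SWAP$ exchange $\reg L_A$ and $\reg L_B$. The protocol \emph{realizes} a
unitary $U$ on $\reg{AB}$ with error $\varepsilon$ if, for every unit vector
$\ket\psi$ on $\reg{ABR}$,
\[
\big\|\SWAP\ket{\Psi_1(\psi)}-\ket{\Psi_0(U\psi)}\big\|\le\varepsilon .
\]
\end{definition}

For example, a product unitary is realized with $\ell=0$, and the exchange of
$\reg A$ and $\reg B$ with $\ell=c$. The definition compares vectors, so it is
sensitive to the global phase of $U$. This matters when the two runs are
interfered.

\subsection{Pipes and Message Maps}

A \emph{pipe} consists of $2c+1$ EPR pairs. We view each end as a flag qubit
followed by $2c$ data qubits, so an end has dimension $2D$. A data state
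$\ket\varphi\in\mathbb C^D$ is stored as $\ket1\ket\varphi$, and the \emph{blank}
state is $\ket\perp=\ket0\ket{0^{2c}}$. The \emph{message map} of a unitary $V$
on $\mathbb C^D$ is
\[
G_V=\proj0\otimes I+\proj1\otimes V .
\]
The players share $N=2^\ell$ pipes, indexed by $\bits^\ell$. Pipe $i$ has ends
$\reg A_i$ and $\reg B_i$. We write
\[
\ket{\wet_p(\varphi;V)}
=\big(\ket1\ket\varphi\big)_{\reg A_p}\ket\perp_{\reg B_p}\otimes
\bigotimes_{i\ne p}(G_V\otimes I)\ket\Phi_{\reg A_i\reg B_i}
\]
for the state in which pipe $p$ is wet with $\varphi$ and $G_V$ has been applied
to every dry pipe. For fixed $p$ and $V$ this is a linear isometry in $\varphi$,
so the notation also makes sense when $\varphi$ is entangled with other
registers.

\begin{fact}\label{fact:hose}
For every unitary $V$ on $\mathbb C^D$,
\begin{align*}
\Big(\bigotimes_i(G_V)_{\reg A_i}\Big)\ket{\wet_p(\varphi;I)}
 &=\ket{\wet_p(V\varphi;V)},\\
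\Big(\bigotimes_i(G_V^{\mathsf T})_{\reg B_i}\Big)\ket{\wet_p(\varphi;I)}
 &=\ket{\wet_p(\varphi;V)}.
\end{align*}
\end{fact}

\begin{proof}
On each pipe $i\neq p$, both operations produce $(G_V\otimes I)\ket\Phi$, by
Fact~\ref{fact:basic}(a). On pipe $p$ we have
$G_V\ket1\ket\varphi=\ket1V\ket\varphi$ and
$G_V^{\mathsf T}\ket\perp=\ket\perp$.
\end{proof}

\section{Characterizing bipartite unitaries by swap protocols}\label{sec:char}

We first give two procedures, each of which reaches the same target state
whichever player takes the lead. We then combine them into a swap protocol for an
arbitrary unitary.

\subsection{Either player can collect the data}

For $a,b\in\bits^{2c}$ put $P_{ab}=P_a\otimes P_b$. Given $\ket\psi$ on
$\reg{ABR}$, define
\[
\ket{\Pad(\psi)}=\frac1D\sum_{a,b\in\bits^{2c}}
\ket a_{\reg K_A}\ket b_{\reg K_B}\ket{a+b}_{\reg S}\otimes
\big(P_{ab}\ket\psi\big)_{\reg{QR}} .
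\]
Here the $2c$-qubit register $\reg Q$ takes the place of $\reg{AB}$. By
Fact~\ref{fact:basic}(b), the reduced state on $\reg Q$ is $I/D$ for every unit
vector $\ket\psi$.

\begin{lemma}\label{lem:pad}
Using local unitaries and $3c$ EPR pairs, the players can turn $\ket\psi$ into
exactly $\ket{\Pad(\psi)}$, with no other registers left over, in each of the
following two ways:
\begin{enumerate}
\item[(0)] Alice ends with $\reg K_A,\reg Q$ and Bob ends with $\reg K_B,\reg S$;
\item[(1)] Alice ends with $\reg K_A,\reg S$ and Bob ends with $\reg K_B,\reg Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (0), write $2c$ of the pairs as $2^{-c}\sum_a\ket a\ket a$. Call Alice's half
$\reg K_A$ and Bob's half $\reg S$. Alice applies $P_a$ to $\reg A$, controlled
on $\reg K_A$.

Bob applies the unitary $\ket{\Phi_b}\mapsto\ket b$ to $\reg B$ and his half of
the remaining $c$ pairs, and calls the result $\reg K_B$. By
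Fact~\ref{fact:basic}(c), each $b$ occurs with amplitude $2^{-c}$, and Alice's
half of these pairs then holds Bob's input with $P_b$ applied. She appends this
half to $\reg A$ to form $\reg Q$. Finally Bob adds $\reg K_B$ into $\reg S$. The
resulting state is $\ket{\Pad(\psi)}$.

For (1), exchange the roles of the players. The $2c$ pairs now supply $b$,
Alice's change of basis supplies $a$, and Bob forms $\reg Q$ by placing his half
of the $c$ pairs in front of $\reg B$.
\end{proof}

\subsection{Either player can open the tap}

Let $\reg P$ be an $\ell$-qubit register. The \emph{ideal tap} is the isometry
\[
\Tap\ket\varphi_{\reg Q}
=\frac1{\sqrt N}\sum_{p\in\bits^\ell}\ket p_{\reg P}\ket{\wet_p(\varphi;I)} .
\]
It always puts the data at Alice's end. Nevertheless, either player can
approximate it alone.

\begin{lemma}\label{lem:tap}
Let $N\ge D$, and suppose that one of the players, Alice or Bob, holds $\reg Q$.
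There is an isometry $V$, from $\reg Q$ and that player's pipe ends to $\reg P$
and the same pipe ends, with the following property. For every register
$\reg R'$ and every unit vector $\ket\varphi$ on $\reg Q\reg R'$ whose reduced
state on $\reg Q$ is $I/D$,
\[
\big\|V\ket\varphi\ket\Phi^{\otimes N}-\Tap\ket\varphi\big\|\le\sqrt{2D^2/N}.
\]
\end{lemma}

\begin{proof}
For a given $V$, let $\Delta$ be the linear map
$\ket\chi\mapsto V\ket\chi\ket\Phi^{\otimes N}-\Tap\ket\chi$ on $\mathbb C^D$.
For every admissible $\ket\varphi$, the square of the left-hand side equals
$\Tr(\Delta^\dagger\Delta)/D$. It is therefore enough to treat the case where
$\reg R'$ has $2c$ qubits and $\ket\varphi=\ket\Phi_{\reg Q\reg R'}$.

Let $\mathcal X$ be the space of $\reg R'$ together with the \emph{other}
player's pipe ends. Its dimension is $M=D(2D)^N$. The reduced state of
$\ket\varphi\ket\Phi^{\otimes N}$ on $\mathcal X$ is $I/M$. Since $\reg P$ is not
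part of $\mathcal X$, the reduced state of $\Tap\ket\varphi$ is
\[
\tau=\frac1N\sum_p\tau_p,\qquad
\tau_p=\sigma_{\reg R',p}\otimes\bigotimes_{i\ne p}\frac{I_i}{2D},
\]
where the indices $p$ and $i$ refer to the other player's ends. If Alice holds
$\reg Q$, then $\sigma=(I/D)\otimes\proj\perp$. If Bob holds $\reg Q$, then
$\sigma$ is the pure state whose flag is $1$ and whose data qubits are maximally
entangled with $\reg R'$. In both cases the reduced state of $\sigma$ on
$\reg R'$ is $I/D$.

We compute the purity of $\tau$. For the diagonal terms,
\[
\Tr(\tau_p^2)=(2D)^{-(N-1)}\Tr(\sigma^2)\le\frac{2D^2}M .
\]
For $p\ne p'$, tracing out ends $p$ and $p'$ replaces both copies of $\sigma$ by
$I/D$, so
\[
\Tr(\tau_p\tau_{p'})=(2D)^{-N}\Tr\big((I/D)^2\big)=\frac1M .
\]
Hence $M\Tr(\tau^2)\le1+2D^2/N$.

Let $\lambda_1,\dots,\lambda_M\ge0$ be the eigenvalues of $M\tau$. Their average
is $1$. The acting player's input space has dimension $D(2D)^N$, which is at most
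the dimension $N(2D)^N$ of the output space. So Fact~\ref{fact:uhlmann} gives an
isometry $V$ for which the inner product of $\Tap\ket\varphi$ and
$V\ket\varphi\ket\Phi^{\otimes N}$ equals $\frac1M\sum_k\sqrt{\lambda_k}$. The
squared distance between these unit vectors is
\[
2-\frac2M\sum_k\sqrt{\lambda_k}
=\frac1M\sum_k\big(\sqrt{\lambda_k}-1\big)^2
\le\frac1M\sum_k(\lambda_k-1)^2
=M\Tr(\tau^2)-1\le\frac{2D^2}N .\qedhere
\]
\end{proof}

\subsection{Every unitary is a short swap}

We can now prove the structural theorem.

\begin{theorem}\label{thm:swap}
Let $0<\delta<1$ and $\ell=4c+2\lceil\log(1/\delta)\rceil+1$. Every unitary $U$
on $\reg{AB}$ is realized with error $2\delta$ by an $\ell$-qubit swap protocol.
The shared state consists of $3c+(2c+1)2^\ell$ EPR pairs.
\end{theorem}

\begin{proof}
The shared state consists of the $3c$ pairs of Lemma~\ref{lem:pad} and $N=2^\ell$
pipes. The choice of $\ell$ gives $N\ge D$ and $2D^2/N\le\delta^2$. Put
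\[
U_{ab}=P_{ab}UP_{ab}^\dagger,\qquad\text{so that}\qquad U_{ab}P_{ab}=P_{ab}U .
\]
A player who holds $\reg S$ and one of $\reg K_A,\reg K_B$ can apply unitaries
controlled on the pair $(a,b)$. For $s\in\bits^{2c}$, let
$\overline s\in\bits^\ell$ be $s$ followed by zeros. The two runs are as follows.

\textbf{Run 0.} The players perform procedure (0) of Lemma~\ref{lem:pad}. Alice
applies her isometry from Lemma~\ref{lem:tap} and takes $\reg P$ as her label.
Controlled on $(a,b)$, Bob applies $G_{U_{ab}}^{\mathsf T}$ to each of his pipe
ends. He takes $\reg S$, extended by zeros, as his label.

\textbf{Run 1.} The players perform procedure (1) of Lemma~\ref{lem:pad}. Bob
applies his isometry from Lemma~\ref{lem:tap} and takes $\reg P$ as his label.
Controlled on $(a,b)$, Alice applies $G_{U_{ab}}$ to each of her pipe ends. She
takes $\reg S$, extended by zeros, as her label.

In both runs, $\reg W_A$ consists of $\reg K_A$ and Alice's pipe ends, and
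$\reg W_B$ consists of $\reg K_B$ and Bob's pipe ends. Every step is a local
isometry, so this is a swap protocol.

Let $\ket{\Psi_j^\circ(\psi)}$ be the state obtained in run $j$ when the isometry
of Lemma~\ref{lem:tap} is replaced by the ideal tap. The lemma applies to
$\ket{\Pad(\psi)}$, because that state is maximally mixed on $\reg Q$. The steps
after the tap preserve distances. Hence, for every unit vector $\ket\psi$ and
each $j\in\bits$,
\begin{equation}\label{eq:ideal}
\big\|\ket{\Psi_j(\psi)}-\ket{\Psi_j^\circ(\psi)}\big\|\le\delta .
\end{equation}
Immediately after the ideal tap, the state in either run is
\[
\frac1{D\sqrt N}\sum_{a,b,p}
\ket p_{\reg P}\ket{a+b}_{\reg S}\ket a_{\reg K_A}\ket b_{\reg K_B}
\ket{\wet_p(P_{ab}\psi;I)} .
\]
We apply Fact~\ref{fact:hose} to each term, with $V=U_{ab}$, and obtain
\begin{align*}
\ket{\Psi_0^\circ(\psi)}&=\frac1{D\sqrt N}\sum_{a,b,p}
\ket p_{\reg L_A}\ket{\overline{a+b}}_{\reg L_B}
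\ket a_{\reg K_A}\ket b_{\reg K_B}\ket{\wet_p(P_{ab}\psi;U_{ab})},\\
\ket{\Psi_1^\circ(\psi)}&=\frac1{D\sqrt N}\sum_{a,b,p}
\ket{\overline{a+b}}_{\reg L_A}\ket p_{\reg L_B}
\ket a_{\reg K_A}\ket b_{\reg K_B}\ket{\wet_p(P_{ab}U\psi;U_{ab})}.
\end{align*}
Thus $\SWAP\ket{\Psi_1^\circ(\psi)}=\ket{\Psi_0^\circ(U\psi)}$ exactly. Now
use~\eqref{eq:ideal} for run~1 on $\ket\psi$ and for run~0 on $U\ket\psi$. The
triangle inequality gives error at most $2\delta$.
\end{proof}

A first consequence concerns non-local quantum computation.

\begin{corollary}\label{cor:nlqc}
Let $U,\delta,\ell$ and the shared state $\ket\Omega$ be as in
Theorem~\ref{thm:swap}. With one simultaneous exchange of $\ell$ qubits in each
direction, the players can map every input $\ket\psi\ket\Omega$ to a state within
trace distance $2\delta$ of $(U\ket\psi)\ket\Omega$.
\end{corollary}

\begin{proof}
The players perform run~1 and exchange their labels. The trace distance between
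pure states is at most the Euclidean distance between their vectors, so the state
is now within trace distance $2\delta$ of $\ket{\Psi_0(U\psi)}$. Every isometry
has a channel that inverts it on its range. The players apply such channels for
$\mathcal A_0$ and $\mathcal B_0$. These map $\ket{\Psi_0(U\psi)}$ to
$(U\ket\psi)\ket\Omega$ and do not increase trace distance.
\end{proof}

Linear communication is necessary here, as the exchange of $\reg A$ and $\reg B$
shows. Some error is necessary too: Haar-almost every bipartite unitary has no
exact one-round implementation with finite-dimensional resources~\cite{FGMS26}.

\section{Relating the simultaneous message models}\label{sec:smp}

In this section we turn swap protocols into simultaneous protocols with classical
messages.

\subsection{Interfering two runs with classical messages}

\begin{lemma}\label{lem:test}
Let $\ket{\Psi_0},\ket{\Psi_1}$ be unit vectors on the $\ell$-qubit labels
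$\reg L_A,\reg L_B$ and any other registers. Suppose that each player also holds
a control qubit, and that the joint state is
\[
\tfrac1{\sqrt2}\big(\ket{00}\ket{\Psi_0}+\ket{11}\ket{\Psi_1}\big).
\]
Using $\ell$ EPR pairs and local measurements, Alice can obtain $(u,f)$ and Bob
can obtain $(w,g)$, with $u,w\in\bits^{2\ell}$ and $f,g\in\bits$, such that the
bit $z=u\cdot w+f+g$ satisfies
\[
\mathbb E\big[(-1)^z\big]=\Real\bra{\Psi_0}\SWAP\ket{\Psi_1}.
\]
\end{lemma}

\begin{proof}
Write the EPR pairs as $2^{-\ell/2}\sum_v\ket v\ket v$ and call their halves the
\emph{masks}. Each player adds the mask into the label and measures the label in
the computational basis. Call the outcomes $\alpha$ for Alice and $\beta$ for
Bob. Each player then measures the control qubit and the mask in the Hadamard
basis. Call these outcomes $(e_A,t_A)$ and $(e_B,t_B)$, both in
$\bits\times\bits^\ell$. Set
\[
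u=(t_A,\alpha),\quad f=e_A+t_A\cdot\alpha,\qquad
w=(\beta,t_B),\quad g=e_B+t_B\cdot\beta .
\]
With $d=\alpha+\beta$, this gives $z=e_A+e_B+(t_A+t_B)\cdot d$.

Expand $\ket{\Psi_j}=\sum_{k,k'}\ket k_{\reg L_A}\ket{k'}_{\reg L_B}
\ket{\eta_j(k,k')}$. After the outcomes $\alpha,\beta$, the unnormalized state of
the controls, the masks and the other registers is
\[
2^{-(\ell+1)/2}\sum_{j,v}\ket{j,j}\ket{v,v}\ket{\eta_j(\alpha+v,\beta+v)} .
\]
For these $\alpha,\beta$, the sign $(-1)^z$ is the outcome of measuring the
observable $X\otimes X\otimes X^d\otimes X^d$ on the controls and masks, where
$X^d=\bigotimes_iX^{d_i}$. This observable maps $\ket{j,j}\ket{v,v}$ to
$\ket{1-j,1-j}\ket{v+d,v+d}$. Moreover $\alpha+v+d=\beta+v$ and
$\beta+v+d=\alpha+v$. Summing over $\alpha$ and $\beta$, we get
\[
\mathbb E\big[(-1)^z\big]=2^{-(\ell+1)}\sum_{\alpha,\beta,v,j}
\big\langle\eta_{1-j}(\beta+v,\alpha+v)\,\big|\,
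\eta_j(\alpha+v,\beta+v)\big\rangle .
\]
For each of the $2^\ell$ values of $v$, the pair $(k,k')=(\alpha+v,\beta+v)$
ranges over all pairs of labels. So the right-hand side equals
\[
\frac12\sum_{j,k,k'}\big\langle\eta_{1-j}(k',k)\,\big|\,\eta_j(k,k')\big\rangle
=\frac12\Big(\bra{\Psi_1}\SWAP\ket{\Psi_0}+\bra{\Psi_0}\SWAP\ket{\Psi_1}\Big),
\]
which is the claimed real part.
\end{proof}

To hide everything except $z$ we use the standard private protocol for inner
product; see for instance~\cite{LVW17}.

\begin{fact}\label{fact:ip}
Suppose Alice holds $(u,f)$ and Bob holds $(w,g)$, both in $\bits^m\times\bits$.
Using $2m+1$ shared random bits, they can compute $(u',f')$ and $(w',g')$ of the
same lengths that are jointly uniform subject to
$u'\cdot w'+f'+g'=u\cdot w+f+g$.
\end{fact}

\begin{proof}
Take uniform $r,r'\in\bits^m$ and $h\in\bits$, and let
\[
u'=u+r,\quad f'=f+u\cdot r'+h,\qquad w'=w+r',\quad g'=g+r\cdot w'+h .
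\]
The equation holds because $u'\cdot w'=u\cdot w+u\cdot r'+r\cdot w'$. The triple
$(u',w',f')$ is uniform, and the equation determines $g'$ from it.
\end{proof}

\subsection{Classical messages simulate quantum messages}

Our main theorem follows by running a swap protocol in superposition.

\begin{theorem}\label{thm:main}
Let $\{M_0,M_1\}$ be a two-outcome POVM on $c$ qubits of Alice and $c$ qubits of
Bob, and let $0<\delta<1$. There is a simultaneous protocol, using
$O(c\,16^c/\delta^2)$ EPR pairs between the players, with the following
properties for every state $\rho$ of the $2c$ qubits.
\begin{enumerate}
\item Alice sends a classical message $(u',f')$ and Bob sends a classical message
$(w',g')$. Each has $8c+4\lceil\log(1/\delta)\rceil+3$ bits.
\item The referee outputs $z=u'\cdot w'+f'+g'$, and
$\big|\Pr[z=0]-\Tr(M_0\rho)\big|\le\delta$.
\item Conditioned on $z$, the pair of messages is uniform among all pairs with
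output $z$.
\end{enumerate}
\end{theorem}

\begin{proof}
The matrix $H=M_0-M_1$ is Hermitian with eigenvalues in $[-1,1]$, so
\[
U=H+i\sqrt{I-H^2}
\]
is unitary. Let $\ket\psi$ be a purification of $\rho$ on $\reg{ABR}$. Then
\begin{equation}\label{eq:real}
\Real\bra\psi U\ket\psi=\Tr(H\rho)=2\Tr(M_0\rho)-1 .
\end{equation}

Take the $\ell$-qubit swap protocol for $U$ from Theorem~\ref{thm:swap}. The
players use one more EPR pair as their control qubits. Alice applies
$\sum_j\proj j\otimes\mathcal A_j$ and Bob applies
$\sum_j\proj j\otimes\mathcal B_j$. These are local isometries, since the two
runs have the same input and output registers. The state becomes
\[
\tfrac1{\sqrt2}\big(\ket{00}\ket{\Psi_0(\psi)}+\ket{11}\ket{\Psi_1(\psi)}\big).
\]
The players perform the measurements of Lemma~\ref{lem:test}. They then apply
Fact~\ref{fact:ip} with $m=2\ell$, obtaining the shared random bits from fresh
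EPR pairs, and send the results. Each message has $2\ell+1$ bits. This proves
items 1 and 3. The number of EPR pairs is $O(c\,2^\ell)=O(c\,16^c/\delta^2)$.

For item 2, Lemma~\ref{lem:test} gives
\[
2\Pr[z=0]-1=\Real\bra{\Psi_0(\psi)}\SWAP\ket{\Psi_1(\psi)} .
\]
By Theorem~\ref{thm:swap} and Cauchy--Schwarz, the right-hand side is within
$2\delta$ of $\Real\langle\Psi_0(\psi)|\Psi_0(U\psi)\rangle$. Run~0 is an
isometry, so this last quantity equals $\Real\bra\psi U\ket\psi$. Item 2 now
follows from~\eqref{eq:real}.
\end{proof}

\begin{corollary}\label{cor:collapse}
There is an absolute constant $C$ such that, for every partial Boolean function
$F$,
\[
\Qe(F)\le\Rent(F)\le\PSM(F)\le C\cdot\Qe(F)
\qquad\text{and}\qquad
\Qe(F)\le\PSQM(F)\le\PSM(F).
\]
\end{corollary}

\begin{proof}
All the inequalities are immediate from the definitions except
$\PSM(F)\le C\cdot\Qe(F)$. If $\Qe(F)=0$, then $F$ is constant and all four
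measures vanish.

Otherwise, repeat an optimal $\Qe$ protocol a constant number of times in
parallel and take the majority, so that the error is at most $1/12$. Append
qubits in state $\ket0$ to the shorter message, so that each message has
$c=O(\Qe(F))$ qubits. The referee's decision is a POVM $\{M_0,M_1\}$ on these
$2c$ qubits. It does not depend on $(x,y)$, so both players know it.

The players prepare their quantum messages as before. Instead of sending them,
they run the protocol of Theorem~\ref{thm:main} on them with $\delta=1/12$. The
cost is $O(c)$, and the output differs from $F(x,y)$ with probability at most
$1/6$.

Let $\pi_z$ be the uniform distribution on message pairs with output $z$. By
item 3 of the theorem, the messages have distribution
$\Pr[z=0]\,\pi_0+\Pr[z=1]\,\pi_1$. This is within trace distance $1/6$ of
$\pi_{F(x,y)}$, so the protocol is private.
\end{proof}

\subsection{Relations with few valid answers}

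In a relational problem, each input has a set of valid answers and the referee
may output any one of them. The case $s=1$ below is that of a function with $t$
output bits.

\begin{corollary}\label{cor:relations}
Fix a constant $\gamma\in(0,1)$. Consider a relation with answers in $\bits^t$
and at most $s$ valid answers on each input. Suppose it has an entangled
simultaneous protocol with error $\varepsilon$ in which each player sends $c$
qubits. Then it has an entangled simultaneous protocol with error at most
$\varepsilon+\gamma$ in which the players send $O(s^2t(c+t))$ classical bits.
\end{corollary}

\begin{proof}
We may assume $s\le2^t$. Fix an input, let $\mu$ be the distribution of the
original referee's answer $o$, and put $\delta=\gamma/(12s)$.

In one \emph{trial}, the players prepare fresh quantum messages and draw a shared
uniform $r\in\bits^t$, which Alice sends to the referee. The bit $r\cdot o$ is
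the outcome of a two-outcome POVM on the messages. The players simulate this POVM
by Theorem~\ref{thm:main}, and the referee obtains a bit $z$. For every
$o'\in\bits^t$ we have $\mathbb E_{r,\,o\sim\mu}[(-1)^{r\cdot(o+o')}]=\mu(o')$,
and therefore
\[
\Big|\mathbb E\big[(-1)^{z+r\cdot o'}\big]-\mu(o')\Big|\le2\delta .
\]
The players run $T=\lceil2\delta^{-2}\ln(2^{t+2}/\gamma)\rceil$ independent
trials in parallel. Let $\widehat\mu(o')$ be the average of
$(-1)^{z+r\cdot o'}$ over the trials. By Hoeffding's inequality and a union
bound, $|\widehat\mu(o')-\mu(o')|\le3\delta$ holds for all $o'$, except with
probability at most $2^{t+1}e^{-T\delta^2/2}\le\gamma/2$.

The referee sets $\nu(o')=\max\{0,\widehat\mu(o')-3\delta\}$. If
$\sum_{o'}\nu(o')\le1$, he outputs each $o'$ with probability $\nu(o')$ and
answers arbitrarily with the remaining probability. Otherwise he answers
arbitrarily. When all the estimates are accurate, $\mu-6\delta\le\nu\le\mu$
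pointwise. In that case $\sum_{o'}\nu(o')\le1$, and the answer is valid with
probability at least $1-\varepsilon-6\delta s=1-\varepsilon-\gamma/2$. So the
total error is at most $\varepsilon+\gamma$.

There are $T=O(s^2t)$ trials, and each costs $t+O(c+\log(1/\delta))=O(c+t)$ bits.
\end{proof}

\end{document}
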